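\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Stable}{Stable}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
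\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Nilpotence and thick subcategories for $BP_*BP$-comodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the thick subcategories of compact objects in the stable category of $BP_*BP$-comodules, at every prime. The Balmer spectrum is the space of formal groups equipped with a one-parameter group of automorphisms, taken up to isomorphism and rescaling. The proof combines a nilpotence theorem, which strengthens the weak nilpotence theorem of Barthel and Heard, with a construction of finite complexes of prescribed support from Steinberg modules.
\end{abstract}

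\maketitle
\tableofcontents

\section{Introduction}

By the work of Devinatz, Hopkins, and Smith \cite{DHS,HS}, the thick subcategories of finite $p$-local spectra are indexed by the heights of formal groups. The algebraic model for this picture is Hovey's category $\Stable_{BP_*BP}$ \cite{Hov}. Its compact objects are the perfect complexes on the moduli stack of formal groups, and the homotopy of its unit is the Adams--Novikov $E_2$-term. It is also the category of modules over the cofiber of $\tau$ in $BP$-synthetic spectra \cite{Pst}, and it has a similar meaning in motivic homotopy theory \cite{GWX}.

In this category height is not enough, because the Adams--Novikov $E_2$-term has non-nilpotent elements of positive filtration. Barthel and Heard \cite[Sec.~5]{BH} showed that the objects $\Tel(n)_*=v_n^{-1}BP_*/I_n$, together with $\Tel(\infty)_*=\F_p$, detect nilpotence. They called this a weak nilpotence theorem: it does not separate the periodicities that occur within a single height, and so it does not determine the thick subcategories. In this paper we show that the missing information is exactly the $p$-torsion in the automorphism group schemes of formal groups.

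\subsection*{Main results}
A ring map $x\colon BP_*\to K$ to an algebraically closed field is a $p$-typical formal group law. Let $G_x$ be its group scheme of strict automorphisms. Pullback along $x$ turns comodules into representations of $G_x$. We call a group scheme \emph{elementary} if it embeds in a product of copies of $\Ga$. The following is proved in Section~\ref{sec:nil}.

\begin{thm*}[Algebraic nilpotence theorem]
A map in $\Stable_{BP_*BP}$ with compact source is smash nilpotent if and only if it is so after restriction to every elementary subgroup of every $G_x$. The same criterion detects nilpotence of self maps of compact objects, and of elements in the homotopy of ring objects.
\end{thm*}

Modulo nilpotents, the cohomology of an elementary group scheme is a polynomial ring. To assemble the spectra of these rings, we let $K\gen z$ be the ring of formal sums $\sum c_az^a$, where $a$ runs over $\Z[1/p]\cap[0,1)$ and has bounded digit sum in base $p$. A \emph{point} is a pair $\xi=(x,g)$, where $g\in G_x(K\gen z)$ satisfies $g(z+z')=g(z)g(z')$. These pairs are the geometric points of an explicit affine scheme $\Spec R$. Let $\fX$ be the quotient of the space $\Spec R$ by isomorphisms of formal group laws and rescaling of $z$.

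For a compact object $Z$, the coefficient of $z^{1/p}$ in $g$ acts on $x^*Z$ as an operator $u$ with $u^p=0$. We say that $\xi$ lies in $\supp Z$ if $x^*Z$ is not perfect over $K[u]/u^p$. Our main result is proved in Section~\ref{sec:thick}.

\begin{thm*}[Algebraic thick subcategory theorem]
For every prime $p$, the map $\xi\mapsto\{Z:\xi\notin\supp Z\}$ is a homeomorphism
\[
\fX\xrightarrow{\ \sim\ }\Spc(\Stable_{BP_*BP}^{\omega}).
\]
The supports of compact objects are exactly the invariant closed subsets of $\Spec R$ that can be cut out by finitely many equations. Thick subcategories correspond bijectively to unions of such subsets.
\end{thm*}

At finite height the answer is short, see Section~\ref{sec:fibers}. It settles the question on $\Stable_{\Sigma(n)}$ raised in \cite[Sec.~4.2]{BH}.

\begin{cor*}
The space $\Spc(\Stable^\omega_{E(n)_*E(n)})$ has $n+1+\lfloor n/(p-1)\rfloor$ points. For $n\ge1$, the category $\Stable^\omega_{\Sigma(n)}$ has exactly one nonzero proper thick subcategory if $p-1$ divides $n$, and none otherwise.
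\end{cor*}

At height $\infty$ we obtain the classification for the Hopf algebra $P_*=\F_p[t_1,t_2,\ldots]$ dual to the Steenrod reduced powers, at all primes.

\subsection*{Relation to other work}
Krause \cite{Kra} constructed exotic periodicities over $BP_*BP$ as a step towards a classification. The closest earlier results concern the fiber at height $\infty$. At $p=2$, Palmieri \cite{Pal99} proved a nilpotence theorem for the Steenrod algebra and conjectured a classification of thick subcategories, which was established by Litterell \cite{Lit}. At odd primes, Palmieri \cite{Pal26} recently showed that the sub-Hopf algebras with bounded profile function detect nilpotence. He uses unpublished work of Burklund, Levy, and Pstr\k{a}gowski, which we have not seen. At height $\infty$, our nilpotence theorem is close to what his results give in combination with \cite{SFB2}. It is consistent with Wilkerson's counterexample \cite{Wil}, since our elementary subgroups need not be graded or defined over $\F_p$. Lau \cite{Lau} computed the Balmer spectrum of stacks with a finite flat affine cover, which the moduli stack of formal groups does not have. We know of no earlier classification for $BP_*BP$ at any prime, or for $P_*$ at an odd prime.

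Our nilpotence proof adapts the arguments of Serre \cite{Ser} and Quillen--Venkov \cite{QV}, in the form developed in \cite{Wil,SFB2}, to group schemes of infinite type. The description of one-parameter subgroups by commuting matrices is due to Suslin, Friedlander, and Bendel \cite{SFB1}, and infinite sequences of such matrices appear in \cite{Fri}. Theorem~\ref{thm:steinberg} is closely related to a computation of Sobaje for large $p$ \cite{Sob}, and it plays the role of Smith's construction \cite[App.~C]{Rav92}. The cokernel bundles of Section~\ref{sec:thick} are of the kind introduced by Friedlander and Pevtsova \cite{FP11}. The passage from nilpotence to thick subcategories follows \cite{HS}.

\subsection*{Conventions}
Comodules are graded, and thick subcategories are closed under internal shifts. They are then tensor ideals, since the shifts of $BP_*$ generate. We use the following standard facts \cite{Hov}, \cite[Sec.~4]{BHV}. Every comodule is a quotient of a sum of dualizable ones. The category $\Stable^\omega_{BP_*BP}$ is the bounded derived category of dualizable comodules, and it contains all finitely presented comodules. We write $x^*$ for the derived pullback. It forgets the internal grading and is monoidal; the Koszul signs play no role. The letters $K$ and $L$ denote algebraically closed fields, of characteristic $p$ unless they are the target of a map from $BP_*$.

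\section{One-parameter subgroups and supports}\label{sec:points}

In this section we define the space $\fX$ and the support of a compact object.

\subsection{Recollections on elementary group schemes}
For an affine group scheme $H$ over $K$, let $M(H)=\Hom(H,\Ga)=H^1(H,K)$ be the space of primitives of $\cO(H)$. Let $F$ be the $p$th power map on it. On the linear dual $M(H)^*$ we have the additive, $p^{-1}$-semilinear operator
\[
(\sigma\lambda)(m)=\lambda(Fm)^{1/p}.
\]
A group scheme $E$ is elementary if and only if $\cO(E)$ is generated by $M=M(E)$, and then $\cO(E)=\Sym(M)/(m^p-Fm)$. Equivalently, the dual algebra $KE$ is commutative and $p$th powers vanish on its augmentation ideal $J$, see \cite[IV, \S3.6]{DG}. If $E$ is finite, then $KE\cong K[w_1,\ldots,w_k]/(w_i^p)$ and $J/J^2=M^*$.

Let $Z$ be a bounded complex of $K[u]/u^p$-modules. We call $Z$ \emph{$u$-acyclic} if the total complex of
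\[
\cdots\to Z\xrightarrow{u}Z\xrightarrow{u^{p-1}}Z\xrightarrow{u}\cdots
\]
is exact. Such complexes form a thick subcategory of the bounded derived category. A module is $u$-acyclic if and only if it is free, and a complex of finite-dimensional modules is $u$-acyclic if and only if it is perfect. If $u$ acts as zero, then $u$-acyclic means acyclic.

We will use the following known results. For (1) and (4) see \cite[Sec.~5.8]{Ben}, for (2) see \cite{FP07}, and for (3) see \cite{CI} together with the identification of rank and cohomological varieties in \cite[Sec.~5.8]{Ben}.

\begin{prop}\label{prop:known}
Let $E$ be finite and elementary, let $Z,Z'\in D^b(\operatorname{mod}E)$, and let $w$ range over $(J\setminus J^2)\cup\{0\}$.
\begin{enumerate}
\item Whether $Z$ is $w$-acyclic depends only on the class of $w$ in $J/J^2$. If $w\neq0$, then $KE$ is $w$-acyclic.
\item $Z\otimes Z'$ is $w$-acyclic if and only if $Z$ or $Z'$ is.
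\item If $Z'$ is $w$-acyclic whenever $Z$ is, then $Z'\in\Thick(Z)$.
\item \textup{(Dade)} A finite-dimensional $K[u,\ell]/(u^p,\ell^p)$-module is free if and only if it is $w$-acyclic for every nonzero linear combination $w$ of $u$ and $\ell$.
\end{enumerate}
\end{prop}

\subsection{One-parameter subgroups}
For $a=\sum_{i\ge1}a_ip^{-i}\in\Z[1/p]\cap[0,1)$ with digits $0\le a_i<p$, put $|a|=\sum a_i$. For an $\F_p$-algebra $A$, let $A\gen z$ be the set of formal sums $\sum c_az^a$ whose nonzero terms have bounded $|a|$. We multiply them with the convention $z^a=0$ for $a\ge1$. Each coefficient of a product is a finite sum: if $a+b=c$ and $a$ has a nonzero digit far beyond the last one of $c$, then the resulting chain of carries makes $|a|+|b|$ large. We define $A\gen{z,z'}$ in the same way. The formula
\[
(z+z')^a=\prod_i(z^{p^{-i}}+z'^{\,p^{-i}})^{a_i}
\]
gives a ring map $A\gen z\to A\gen{z,z'}$.

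\begin{defn}
A \emph{one-parameter subgroup} of an affine group scheme $H$ over $A$ is an element $g\in H(A\gen z)$ with $g(z+z')=g(z)g(z')$. We write $g=\sum d_az^a$ with linear maps $d_a\colon\cO(H)\to A$, and put $u_i(g)=d_{p^{-i}}$ and $u(g)=u_1(g)$.
\end{defn}

Comparing coefficients shows that the $u_i$ commute under convolution, that $u_i^p=0$, and that $d_a=\prod_iu_i^{a_i}/a_i!$. Hence the one-parameter subgroups of $\GL(V)$ over $K$ are the elements
\[
g_y=\prod_{i\ge1}\exp(z^{p^{-i}}y_i),
\]
where $y=(y_1,y_2,\ldots)$ is a sequence of commuting endomorphisms with $y_i^p=0$, and $\exp$ is the exponential truncated below degree $p$. For $c\in K$, the \emph{rescaling} $z\mapsto c^pz$ multiplies $u_i$ by $c^{p^{1-i}}$. Accordingly we write $c\cdot y=(c^{p^{1-i}}y_i)_i$.

\begin{lem}\label{lem:oneparam}
\begin{enumerate}
\item A one-parameter subgroup $g$ of $H$ over $K$ factors through a smallest closed subgroup $\gen g$, and $\gen g$ is elementary.
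\item If $E$ is elementary, then $g\mapsto u(g)|_{M(E)}$ is a bijection from the one-parameter subgroups of $E$ to $M(E)^*$.
\item Every elementary subgroup $E\subseteq G_x$ is an inverse limit of finite group schemes.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The kernel of $g\colon\cO(H)\to K\gen z$ is a Hopf ideal, because $K\gen z\otimes K\gen z$ embeds in $K\gen{z,z'}$ and $g(-z)=g(z)^{-1}$. The $d_a$ span a dense subalgebra of the dual of the quotient, and this subalgebra is generated by commuting elements $u_i$ with $u_i^p=0$.

(2) The primitives of $K\gen z$ are the sums $\sum c_iz^{p^{-i}}$. A linear map from $M(E)$ to these that commutes with $p$th powers has the form $m\mapsto\sum_i(\sigma^{i-1}\lambda)(m)z^{p^{-i}}$ for a unique $\lambda\in M(E)^*$.

(3) In characteristic $0$ the group $G_x$ is trivial, and at finite height it is profinite \cite[App.~A2]{Rav86}. At infinite height, $G_x(L)=1+L\{\!\{F\}\!\}F$ has no $p$-torsion, since the skew power series ring is a domain of characteristic $p$. As $E$ is killed by $p$, the group $E(L)$ is trivial for all $L$. So the augmentation ideal of $\cO(E)$ is nil.
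\end{proof}

\subsection{The space $\fX$}
A \emph{point} is a pair $\xi=(x,g)$ consisting of a map $x\colon BP_*\to K$ and a one-parameter subgroup $g$ of $G_x$. In characteristic $0$ we put $g=1$ and $u_i=0$.

Such pairs make sense over any $\F_p$-algebra. Write $t_j(g)=\sum_{a>0} c_{j,a}z^a$. The $u_i$ are strictly triangular on a homogeneous basis of a dualizable comodule, and $t_j$ is a matrix coefficient of such a comodule, say of rank $n_j$. Therefore $c_{j,a}=0$ for $|a|\ge n_j$. We define
\[
R=BP_*[\,c_{j,a}:0<|a|<n_j\,]/(\text{relations}),
\]
where the relations are $pc_{j,a}=0$ and the coefficients of the mod $p$ equations which say that $g$ is an automorphism of $x$ and that $g(z+z')=g(z)g(z')$. The points are then the geometric points of $\Spec R$. Besides its internal grading, $R$ has a \emph{weight} grading, in which $c_{j,a}$ has weight $pa$. Its part of positive weight $R_+$ is killed by $p$, and $R/R_+=BP_*$.

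\begin{defn}
Two points are \emph{equivalent} if, after embedding their fields in a common one, they differ by an isomorphism of formal group laws and a rescaling by a unit. A subset of $\Spec R$ is \emph{invariant} if it is a union of equivalence classes. The space $\fX$ is the quotient of $\Spec R$ by this relation.
\end{defn}

Let $N$ be an evenly graded dualizable comodule and let $r\ge1$. Let $S=S(N,r)$ be the $BP_*$-algebra of polynomial functions in $r$ endomorphisms $y_1,\ldots,y_r$ of $N$. It is a comodule algebra under conjugation, and we give the entries of $y_i$ weight $p^{1-i}$. Setting $y_i=u_i$ defines a bigraded map $S\to R$. Since $c_{j,a}=d_a(t_j)$, the images of these maps form a directed family with union $R$.

Let $U$ be an evenly graded dualizable comodule, decomposed as a direct sum by weight, and let $U\to S$ be a weight-preserving comodule map. Its zero locus $Y(U)\subseteq\Spec R$ is invariant. We call such subsets \emph{basic}. A finite intersection of basic sets is basic.

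\begin{lem}\label{lem:basic}
The closure of an invariant set is the intersection of the basic sets containing it. An invariant closed set is basic if and only if it can be cut out by finitely many equations. Two points that lie in the same basic sets are equivalent.
\end{lem}
\begin{proof}
Suppose $h\in R$ vanishes on an invariant set $Y$. Then so do its bihomogeneous components, so we may assume that $h$ is bihomogeneous and lift it to some $S$. Write its coaction as $\sum t^\alpha\otimes h_\alpha$. The value of $h$ at the translate of $\xi$ by the strict isomorphism with parameters $t_j\in K$ is $\sum t^\alpha h_\alpha(\xi)$. Hence every $h_\alpha$ vanishes on $Y$. The $h_\alpha$ generate a subcomodule containing $h$, which is the image of a dualizable $U$. Thus $Y\subseteq Y(U)\subseteq V(h)$. This proves the first claim, and the second follows by quasi-compactness of the complement.

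Now translate a point $\xi$ by an isomorphism and a rescaling whose parameters are algebraically independent over $K$. The result is equivalent to $\xi$, and its prime ideal consists of the functions vanishing on the whole class of $\xi$. By the first claim, this ideal is determined by the basic sets containing $\xi$.
\end{proof}

\begin{defn}
The \emph{support} $\supp Z$ of a compact object $Z$ is the set of points $(x,g)$ for which $x^*Z$ is not $u(g)$-acyclic.
\end{defn}

\begin{lem}\label{lem:support}
Supports are basic sets. For each point $\xi$, the compact objects $Z$ with $\xi\notin\supp Z$ form a prime ideal.
\end{lem}
\begin{proof}
Supports are clearly invariant. If $Z$ is a bounded complex of dualizable comodules, then the universal operator $u$ on $R\otimes Z$ gives a $2$-periodic complex of finite free $R$-modules. The locus where its fibers are not exact is defined by rank conditions, so by finitely many equations. The second claim follows from Lemma~\ref{lem:oneparam} and Proposition~\ref{prop:known}(2).
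\end{proof}

\section{The nilpotence theorem}\label{sec:nil}

In this section we first prove a detection theorem for unipotent group schemes, and then apply it one height at a time.

\subsection{Unipotent group schemes}
Let $H$ be a unipotent affine group scheme over $K$ such that $\cO(H)$ has countable dimension. The category $\Stable_H=\Ind(D^b(\operatorname{mod}H))$ is generated by its unit $K$. The cohomology $H^*(H,X)$ is computed by the cobar complex for compact $X$, and commutes with filtered colimits. It therefore commutes with field extensions, takes decreasing intersections of closed subgroups to colimits, and satisfies Shapiro's lemma for normal subgroups.

For a map $f\colon K\to X$, let $T_f=\colim_nX^{\otimes n}$ be its telescope. If $C$ is compact, then $T_f\otimes C=0$ if and only if $f^{\otimes n}\otimes C=0$ for some $n$. In this subsection, nilpotent means smash nilpotent.

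\begin{prop}\label{prop:unipotent}
If $f\colon K\to X$ is not nilpotent, then there are an extension $L/K$ and an elementary subgroup of $H_L$ on which $f$ is not nilpotent.
\end{prop}

Call $H$ \emph{minimal} if $f$ is not nilpotent on $H$, but is nilpotent on every proper closed subgroup of $H_L$, for every $L$. This property survives field extensions.

\begin{lem}\label{lem:minimal}
If $f$ is not nilpotent, then some $H_L$ has a minimal closed subgroup.
\end{lem}
\begin{proof}
Write $H=\lim H_n$ with $H_n$ of finite type. There is no infinite strictly descending chain of closed subgroups of $H_n$ defined over an increasing chain of fields, as we see by passing to the union of the fields. We can thus choose fields $K_1\subseteq K_2\subseteq\cdots$ and closed subgroups $H^{(n)}\subseteq(H^{(n-1)})_{K_n}$, starting from $H^{(0)}=H$, with the following property: $f$ is not nilpotent on $H^{(n)}$, and every closed subgroup of any $(H^{(n)})_L$ on which $f$ is not nilpotent has the same image in $(H_n)_L$ as $(H^{(n)})_L$.

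Let $H'$ be the intersection of the $H^{(n)}$ over $\bigcup K_n$. Then $f$ is not nilpotent on $H'$. A closed subgroup of $H'_L$ on which $f$ is not nilpotent has the same image as $H'_L$ in every $(H_n)_L$, so it equals $H'_L$.
\end{proof}

We recall the Steenrod operations on $H^*(H,K)$, see \cite[Sec.~11]{May} and \cite[Sec.~1]{SFB2}. They are natural, additive, and $p$-semilinear, and they satisfy the Cartan formula. Let $m\in M=M(H)$. For odd $p$ put $b(m)=\beta\cP^0m\in H^2(H,K)$. Then
\[
\cP^0m=Fm,\qquad\cP^0b(m)=b(Fm),\qquad\cP^1b(m)=b(m)^p,
\]
and the remaining operations $\cP^i$ and $\beta\cP^i$ vanish on $m$ and $b(m)$. For $p=2$ we have $Sq^0m=Fm$, and we put $b(m)=Sq^1m=m^2$. We write $K/b(m)$ for the cofiber of $b(m)$.

Let $\bar H$ be the elementary quotient of $H$ whose coordinate ring is generated by $M$. Its cohomology is $\Lambda(M)\otimes\Sym(b(M))$ for odd $p$, and $\Sym(M)$ for $p=2$ \cite[I.4]{Jan}. We call the symmetric algebra the \emph{polynomial part}. Each $\lambda\in M^*$ defines a $K$-algebra map $\ev_\lambda$ from the polynomial part to $K$, by $b(m)\mapsto\lambda(m)^p$ for odd $p$, and by $m\mapsto\lambda(m)$ for $p=2$. Let $\mathfrak a$ be the kernel of $H^*(\bar H,K)\to H^*(H,K)$.

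\begin{lem}\label{lem:qv}
If $f$ is nilpotent on the kernel of $m\colon H\to\Ga$, then $T_f\otimes\bigotimes_{i<r}K/b(F^im)=0$ for some $r$.
\end{lem}
\begin{proof}
Let $\Pi_r\subseteq\cO(\Ga)$ be the representation on polynomials of degree less than $p^r$. Let $\varphi\colon\Sigma^{-1}(\Pi_r/K)\to K$ be the fiber of the inclusion of the constants.

We claim that $\varphi^{\otimes k}\otimes\Pi_r=0$ for $k\ge p^r$. Grade everything by the degree of polynomials. The map in question is a class of degree zero in $H^k(\Ga,W)$, where $W=\Hom((\Pi_r/K)^{\otimes k}\otimes\Pi_r,\Pi_r)$. This module lives in degrees at least $-(k+1)(p^r-1)$. It is injective over the Frobenius kernel $\alpha_{p^r}$, because $\Pi_r$ is, so $H^k(\Ga,W)=H^k(\Ga/\alpha_{p^r},W^{\alpha_{p^r}})$. The normalized cobar complex shows that this group lives in degrees at least $kp^r-(k+1)(p^r-1)>0$, which proves the claim.

We now regard $\Pi_r$ as an $H$-module via $m$. The module $\cO(H/\ker m)$ is either one of the $\Pi_r$ or their union. By Shapiro's lemma, $f^{\otimes n}$ maps to zero in $H^0(H,\Pi_r\otimes X^{\otimes n})$ for some $n$ and $r$. So $f^{\otimes n}$ factors through $\varphi\otimes X^{\otimes n}$, and the claim gives $T_f\otimes\Pi_r=0$.

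Finally, $\Pi_r$ is the tensor product of the pullbacks of $\Pi_1$ along $F^im$ for $i<r$. Up to a unit, $b(F^im)$ is the class of the pullback of the exact sequence $0\to K\to\Pi_1\to\Pi_1\to K\to0$ given by differentiation. Hence $K/b(F^im)$ lies in the thick subcategory generated by the $i$th factor.
\end{proof}

\begin{lem}\label{lem:lambda}
If $T_f\ne0$, then after a field extension there is a $\lambda\in M^*$ such that:
\begin{enumerate}
\item $T_f\otimes K/b(m_1)\otimes\cdots\otimes K/b(m_k)\neq0$ for all $m_1,\ldots,m_k\in\ker\lambda$;
\item $\ev_\lambda$ vanishes on the intersection of $\mathfrak a$ with the polynomial part.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a basis $e_1,e_2,\ldots$ of $M$. If $T_f\otimes\bigotimes_{i\le j}K/b(e_i)$ is nonzero for all $j$, call this object $T_j$ and put $\lambda=0$.

Otherwise let $s$ be the first index at which it vanishes, and put $T_s=T_f\otimes\bigotimes_{i<s}K/b(e_i)$. This object is nonzero, and $b(e_s)$ acts invertibly on it. Set $\lambda(e_i)=0$ for $i<s$ and $\lambda(e_s)=1$. For $j>s$, the operator $\theta=b(e_j)b(e_s)^{-1}$ makes $H^*(H,T_{j-1})$ a nonzero $K[\theta]$-module. After a field extension there is a scalar $c$ for which $\theta-c^p$ is not bijective. Indeed, if no $c\in K$ works, then the module is a $K(\theta)$-vector space and a transcendental $c$ works. Put $\lambda(e_j)=c$ and $T_j=T_{j-1}\otimes K/b(e_j-ce_s)\ne0$. At the end, pass to the union of the fields.

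In both cases, each $m\in\ker\lambda$ is a linear combination of the elements whose classes we have coned off, so $b(m)$ acts nilpotently on $T_j$ for large $j$. This gives (1). Part (2) is trivial if $\lambda=0$. If $\lambda\neq0$, a homogeneous polynomial $q$ is congruent, modulo elements acting nilpotently on $T_j$ for large $j$, to $\ev_\lambda(q)$ times a power of $b(e_s)$, or of $e_s$ if $p=2$. So $q\in\mathfrak a$ forces $\ev_\lambda(q)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unipotent}]
By Lemma~\ref{lem:minimal} we may assume that $H$ is minimal, and we show that $H=\bar H$. Choose $\lambda$ as in Lemma~\ref{lem:lambda}, and let $\Omega\subseteq M^*$ be the span of the $\sigma^i\lambda$ for $i\ge0$.

No nonzero $m\in M$ is killed by $\Omega$. Otherwise all $F^im$ would lie in $\ker\lambda$, while $f$ is nilpotent on the proper subgroup $\ker m$. This contradicts Lemmas~\ref{lem:qv} and~\ref{lem:lambda}(1). Consequently, $\Omega$ surjects onto the dual of every finite-dimensional subspace of $M$.

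Next we show that every $\mu\in\Omega$ satisfies condition (2) of Lemma~\ref{lem:lambda}. The set of all $\mu$ satisfying it is stable under scalars. The ideal $\mathfrak a$ is stable under the total operation $\cP_c=\sum c^i\cP^i$ for $c\in K$. Checking on generators of the polynomial part gives
\[
\ev_\mu(\cP_cq)=\ev_{\sigma\mu+c^{1/p^2}\mu}(q)^p.
\]
For $p=2$ the same holds with $\sum c^iSq^i$ and $c^{1/2}$. So our set is stable under all operators $\sigma+c$. Every nonzero skew polynomial in $\sigma$ is a scalar times a product of such operators. Indeed, if it has degree $n\ge1$, its remainder on right division by $\sigma-c$ is a nonconstant polynomial in $c^{1/p^{n-1}}$, which has a root. Hence the set contains $\Omega$.

Suppose that $H'=\ker(H\to\bar H)$ is nontrivial. By unipotence $H^1(H',K)^{\bar H}\neq0$. Since $H^1(\bar H,K)=H^1(H,K)$, the five-term exact sequence gives a nonzero $\alpha\in\mathfrak a$ of degree $2$. If $p=2$, then $\alpha\in\Sym^2M$ vanishes on $\Omega$, which is a contradiction.

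If $p$ is odd, write $\alpha=\omega+b(m)$ with $\omega=\sum m_km_k'\in\Lambda^2M$. Then $\mathfrak a$ contains
\[
\beta\cP^1\beta\cP^0\alpha=\sum_k\bigl(b(m_k)^p\,b(Fm_k')-b(m_k')^p\,b(Fm_k)\bigr).
\]
The value of $\ev_\mu$ on this class is $\omega(\mu,\sigma\mu)^{p^2}$, where we view $\omega$ as an alternating form on $M^*$. So $\omega(\mu,\sigma\mu)=0$ for $\mu\in\Omega$. Substituting $\mu+c\nu$ gives
\[
c\,\omega(\nu,\sigma\mu)+c^{1/p}\omega(\mu,\sigma\nu)=0\quad\text{for all }c\in K,
\]
so that $\omega(\Omega,\sigma\Omega)=0$. Since $\Omega=K\lambda+\sigma\Omega$ and $\omega$ is alternating, $\omega$ vanishes on $\Omega\times\Omega$. Hence $\omega=0$. Then $b(m)\in\mathfrak a$, so $\Omega$ kills $m$. Thus $\alpha=0$, again a contradiction.
\end{proof}

\subsection{The proof of the nilpotence theorem}

\begin{thm}\label{thm:nil}
Let $E$ range over the elementary subgroups of all the $G_x$.
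\begin{enumerate}
\item A map $f\colon Z\to X$ in $\Stable_{BP_*BP}$ with $Z$ compact is smash nilpotent if and only if every $(x^*f)|_E$ is.
\item If $A$ is a ring object, then $\alpha\in\pi_*A$ is nilpotent if and only if every $(x^*\alpha)|_E$ is.
\item A self map of a compact object is nilpotent if and only if it is so on every $E$.
\end{enumerate}
\end{thm}
\begin{proof}
Only the `if' directions need proof. For (1), duality reduces us to $Z=BP_*$. Let $x$ be the Honda formal group law over $\overline{\F}_p$ if $0<n<\infty$, and the additive law over $\overline{\mathbb Q}$ or $\overline{\F}_p$ if $n=0$ or $n=\infty$. For every object $X'$, the natural map
\[
\pi_0(\Tel(n)_*\otimes X')\to H^0(G_x,x^*X')
\]
is injective. For $0<n<\infty$, the change of rings theorem \cite[Thm.~2.10]{MR} identifies the source with cohomology over $\Sigma(n)$, and setting $v_n=1$ is injective in each internal degree. For $n=\infty$ this follows by comparing cobar complexes. For $n=0$, rational comodules are equivalent to graded vector spaces.

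By Proposition~\ref{prop:unipotent}, $x^*f$ is smash nilpotent; in characteristic $0$ this is part of the hypothesis. So some $f^{\otimes k}$ vanishes in $\pi_0(\Tel(n)_*\otimes X^{\otimes k})$, and $T_f\otimes\Tel(n)_*=0$ because $\Tel(n)_*$ is a ring. We conclude as in \cite[Sec.~5.2]{BH}. Since $\F_p=\colim BP_*/I_n$ and the unit is compact, $T_f\otimes BP_*/I_n=0$ for some $n$. The cofiber sequences for $v_{n-1},\ldots,v_1,p$ now give $T_f=0$.

For (2), apply (1) to the map $BP_*\to\alpha^{-1}A$, whose target vanishes on every $E$. By compactness $(\alpha^n)^{\otimes k}=0$ for some $n$ and $k$, so $\alpha^{nk}=0$. Part (3) is the case of an endomorphism ring.
\end{proof}

\section{The support of the Steinberg module}\label{sec:steinberg}

This section supplies the representations from which our finite complexes will be built. Let $V$ have dimension $n$ over $K$, and put $\rho=(n-1,\ldots,1,0)$. The Steinberg module $\St_r=\St_r(V)$ is the simple $\GL(V)$-module of highest weight $(p^r-1)\rho$.

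We need the following facts \cite[II.3.18, II.10.2, II.E]{Jan}. The module $\St_r$ is the reduction of a Weyl module over $\Z$, and it is the tensor product of the first $r$ Frobenius twists of $\St_1$, starting with $\St_1$ itself. The module $\St_1$ is tilting and projective over the first Frobenius kernel. Its character is $e^{(p-1)\rho}\prod_{\alpha>0}(1+e^{-\alpha}+\cdots+e^{-(p-1)\alpha})$.

We abbreviate $u(g_y)$ to $u(y)$, and regard finite tuples as sequences ending in zeros.

\begin{thm}\label{thm:steinberg}
The module $\St_r$ is $u(y)$-acyclic if and only if $(y_1,\ldots,y_r)\ne0$.
\end{thm}
\begin{proof}
On a given representation, $u(y)$ is a polynomial in the entries of finitely many $y_i$. So we may assume $y_i=0$ for $i>s$, and then $\gen{g_y}$ is finite. The Frobenius map sends $g_y$ to the one-parameter subgroup of the twisted sequence $(y_2^{(1)},y_3^{(1)},\ldots)$. By Proposition~\ref{prop:known}(2) we may therefore assume $r=1$. Being $u(y)$-acyclic is an open condition on $y$, and is invariant under conjugation and rescaling by units.

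Suppose that $y_1\ne0$. Put $w_1=1$ and $w_i=(1+\epsilon)p^{1-i}$ for $2\le i\le s$, where the rational number $\epsilon>0$ is so small that $(p-1)\sum_{i\ge2}w_i<1$. Give $y_i$ degree $w_i$, and let $V^w$ be the sum of the images of the monomials in the $y_i$ of degree at least $w$. The largest $w$ with $V^w\neq0$ is at least $1$, so a nonzero monomial of that degree is divisible by $y_1$. Hence the map $\bar y_1$ of degree $1$ induced by $y_1$ on $\operatorname{gr}V$ is nonzero.

Split the filtration, and let $\chi(c)$ act on $\operatorname{gr}^wV$ by $c^{Dw}$, for a sufficiently divisible integer $D>0$. Since $w_i>p^{1-i}$ for $i\ge2$, the family $c^{-D}\cdot\bigl(\chi(c)y\chi(c)^{-1}\bigr)$ tends to $(\bar y_1,0,0,\ldots)$ as $c\to0$. The limit is a nontrivial map from $\alpha_p$ to the first Frobenius kernel, so $\St_1$ is acyclic for it. By openness, $\St_1$ is $u(y)$-acyclic.

Now suppose that $y_1=0$. Then $V$ is a module over the self-injective algebra $K[y_2,\ldots,y_s]/(y_i^p)$, so it embeds in a finite free module $\tilde V$. Grade $\tilde V$ with generators in degree $0$ and with $y_i$ in degree $p^{s-i}$. It lives in degrees from $0$ to $p^{s-1}-1$, and $u(y)$ has degree $p^{s-1}$ on $\St_1(\tilde V)$. If this module were $u(y)$-acyclic, its Poincar\'e polynomial would vanish at a primitive $p^s$th root of unity $\zeta\in\mathbb C$. But up to a monomial this polynomial is a product of factors $1+q^a+\cdots+q^{(p-1)a}$ with $-p^{s-1}<a<p^{s-1}$, and none of these vanishes at $\zeta$. So $\St_1(\tilde V)$ is not $u(y)$-acyclic.

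Conjugation by a cocharacter degenerates the action of $y$ on $\tilde V$ to its action on $V\oplus V'$, where $V'=\tilde V/V$. By openness, $\St_1(V\oplus V')$ is not $u(y)$-acyclic either. Its restriction to the Levi subgroup $\GL(V)\times\GL(V')$ is tilting and projective over the first Frobenius kernel. By \cite[II.E.8]{Jan}, the highest weight $\mu$ of each indecomposable summand satisfies $\langle\mu,\alpha^\vee\rangle\ge p-1$ for all simple roots $\alpha$ of the Levi subgroup. Comparing highest weights, such a summand is a retract of the tensor product of $\St_1(V)\otimes\St_1(V')$ with a tilting module. Proposition~\ref{prop:known}(2) now shows that $\St_1(V)$ is not $u(y)$-acyclic.
\end{proof}

\begin{cor}\label{cor:line}
Let $g$ be a one-parameter subgroup of $\GL(V)$ with $E=\gen g$ finite. Let $y=(y_1,\ldots,y_r)\neq0$ be a tuple of commuting $p$-nilpotent endomorphisms centralized by $E$. Then the $E$-module $\St_r/u(y)\St_r$ fails to be $u(g)$-acyclic if and only if
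\[
(u_1(g),\ldots,u_r(g))=c\cdot y\quad\text{for some }c\in K.
\]
\end{cor}
\begin{proof}
This is clear if $E$ is trivial, so assume that it is not. Put $u=u(g)$ and $\ell=u(y)$. By Theorem~\ref{thm:steinberg}, $\St_r$ is free over $K[\ell]/\ell^p$. Hence $\St_r/\ell\St_r$ is $u$-acyclic if and only if $\St_r$ is free over $K[u,\ell]/(u^p,\ell^p)$. By Dade's lemma, this means that $\St_r$ is $(u+c\ell)$-acyclic for all $c\in K$.

The finite elementary group $E\times\gen{g_y}$ maps to $\GL(V)$ by multiplication. Its one-parameter subgroup $(g,g_{c\cdot y})$ has $u_1\equiv u+c\ell\not\equiv0$ modulo $J^2$. By Proposition~\ref{prop:known}(1) and Theorem~\ref{thm:steinberg}, $\St_r$ fails to be $(u+c\ell)$-acyclic if and only if $g\,g_{c\cdot y}=g_{y'}$ with $y'_1=\cdots=y'_r=0$. As $g_{c\cdot y}^{-1}=g_{(-c)\cdot y}$, this says that $(u_1(g),\ldots,u_r(g))=(-c)\cdot y$.
\end{proof}

\section{The thick subcategory theorem}\label{sec:thick}

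We now show that every basic set is a support, and deduce the classification. Corollary~\ref{cor:line} gives a module that singles out one line of tuples. The idea is to let this line vary over the zero locus of the given equations and to take global sections.

\subsection{A fixed point lemma}

\begin{lem}\label{lem:fixed}
Let $E=\gen g$ be finite, put $u=u(g)$, and let $E$ act on a finitely generated commutative $K$-algebra $A$. Let $\cE$ and $\cG$ be finitely generated equivariant $A$-modules, with $\cE$ projective. If the fiber $\cE_y$ is $u$-acyclic at every $E$-fixed $K$-point $y$, then $\cG\otimes_A\cE$ is $u$-acyclic.
\end{lem}
\begin{proof}
The ring $A^E$ is Noetherian and $A$ is finite over it. The periodic complex of $\cG\otimes_A\cE$ consists of finitely generated $A^E$-modules, so its exactness can be checked after completion at each maximal ideal $\mathfrak m$ of $A^E$. An inverse limit of exact complexes of finite-dimensional vector spaces is exact. We may thus replace $\cG$ by $\cG/\mathfrak m^k\cG$, and then by a simple equivariant subquotient.

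Since $E$ is unipotent, $\cG$ is then generated by an invariant vector. So it is the quotient of $A$ by a maximal $E$-stable ideal, that is, the coordinate ring of the orbit $E/E_y$ of a $K$-point $y$. Hence $\cG\otimes_A\cE$ is induced from the $E_y$-module $\cE_y$. If $E_y=E$, it is $u$-acyclic by assumption. Otherwise it is an iterated extension of copies of $\cO(E/E_y)$. The image of $g$ in $E/E_y$ is nontrivial, so $\cO(E/E_y)$ is $u$-acyclic by Lemma~\ref{lem:oneparam}(2) and Proposition~\ref{prop:known}(1).
\end{proof}

\subsection{Realizing supports}
Let $N$ be an evenly graded dualizable comodule of rank $n$. In a homogeneous basis its coaction is a matrix in $\GL_n(BP_*BP)$, and its grading is a cocharacter. Applying a representation $W$ of $\GL_n$ over $\Z_{(p)}$ to these data makes $BP_*\otimes W$ into a comodule $W(N)$. This construction is exact and monoidal. On the fiber $K\otimes_{BP_*}W(N)$, the group $G_x$ acts through $G_x\to\GL(x^*N)$.

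\begin{thm}\label{thm:realize}
Every basic set is the support of a compact object.
\end{thm}
\begin{proof}
Let $Y=Y(U)$ for a map $U\to S=S(N,r)$. For a point $\xi=(x,g)$, let $y(\xi)$ be the tuple $(u_1(g),\ldots,u_r(g))$ acting on $x^*N$. Thus $\xi\in Y$ if and only if $x^*U$ vanishes at $y(\xi)$.

\emph{Step 1: the points with $y(\xi)=0$.} Let $W$ be the Weyl module lifting $\St_r$. By Theorem~\ref{thm:steinberg}, $W(N)$ has support $\{y(\xi)=0\}$. Let $U_0\to BP_*$ be the weight zero part of $U\to S$. The pullback of its Koszul complex along $x$ is acyclic if $x^*U_0\to K$ is nonzero, and has $K$ as a summand otherwise. So the tensor product $Z'$ of $W(N)$ with this Koszul complex has support $Y\cap\{y(\xi)=0\}$.

\emph{Step 2: the objects $Z_d$.} Let $B$ be the coordinate ring over $\F_p$ of the scheme of $r$-tuples of commuting $n\times n$ matrices with $y_i^p=0$. It is graded by weight, and $B(N)$ is a quotient of $S$. The universal tuple gives a $\GL_n$-equivariant operator $\ell=u(y)$ of weight $1$ on $B\otimes\St_r$, with $\ell^p=0$. Put
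\[
Q=\operatorname{coker}(\ell),\qquad\cE=\End_B(Q).
\]
By Theorem~\ref{thm:steinberg} and Nakayama's lemma, $B\otimes\St_r$ is locally free over $B[\ell]/\ell^p$ away from the origin. So away from the origin $Q$ and $\cE$ are vector bundles, with fibers $Q_y=\St_r/u(y)\St_r$ and $\End(Q_y)$.

Let $\cK=\Lambda^\bullet U\otimes_{BP_*}\cE(N)$ be the Koszul complex of $U\to S$ with coefficients in the $S$-module $\cE(N)$, and let $Z_d$ be its part of weight $d$. This is a bounded complex of comodules that are finite and free over $BP_*/p$, so it is compact.

If $x$ has characteristic $0$, then $x^*Z_d=0$. If $x$ has characteristic $p$, write $\bar\cK$ and $\bar Z_d$ for the termwise base changes to $K$. For a comodule that is free over $BP_*/p$, the groups $\operatorname{Tor}_0$ and $\operatorname{Tor}_1$ over $BP_*$ with $K$ are naturally isomorphic, and the higher ones vanish. This gives a cofiber sequence
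\begin{equation}\label{eq:triangle}
\Sigma\bar Z_d\to x^*Z_d\to\bar Z_d
\end{equation}
of complexes of $G_x$-modules.

The local cohomology of $\cE$ at the origin vanishes in large weights, and the weights of $\Lambda^\bullet U$ are bounded. Hence there is a $d_0$, independent of $x$, such that the local cohomology of $\bar\cK$ at the origin vanishes in all weights $d\ge d_0$.

For the next two steps, fix $\xi=(x,g)$ of characteristic $p$ and put $u=u(g)$. Let $E$ be the image of $\gen g$ in $\GL(x^*N\oplus x^*U)$, which is finite by Lemma~\ref{lem:oneparam}.

\emph{Step 3: if $\xi\notin Y$ and $d\ge d_0$, then $\xi\notin\supp Z_d$.} By \eqref{eq:triangle}, it suffices to show that $\bar Z_d$ is $u$-acyclic. Since $B_K$ is finite over its $E$-invariants, there are finitely many invariant homogeneous elements of positive weight whose only common zero is the origin. In weight $d$, the complex $\bar\cK$ is quasi-isomorphic to its \v Cech complex for these elements. So it is enough to show that $\bar\cK[h^{-1}]$ is $u$-acyclic for each invariant homogeneous $h$ of positive weight.

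Put $A=B_K[h^{-1}]/(x^*U)$. The module $\cE_K[h^{-1}]$ is projective. So the homology groups of $\bar\cK[h^{-1}]$ are its tensor products with the Koszul homology groups of $B_K[h^{-1}]$, which are finitely generated equivariant $A$-modules. We apply Lemma~\ref{lem:fixed}. A fixed point of $A$ is a tuple $y\neq0$ that is centralized by $E$ and at which $x^*U$ vanishes. Then $x^*U$ vanishes at every $c\cdot y$, so $y(\xi)$ is not of this form. By Corollary~\ref{cor:line}, $Q_y$ is $u$-acyclic, and therefore so is $\End(Q_y)$. The lemma shows that the homology of $\bar\cK[h^{-1}]$ is $u$-acyclic, as required.

\emph{Step 4: if $\xi\in Y$ and $y=y(\xi)\ne0$, then $\xi\in\supp Z_d$ for some $d\ge d_0$.} The tuple $y$ is fixed by $E$, and $x^*U$ vanishes at it. So projection to $\Lambda^0$ followed by evaluation at $y$ is an equivariant chain map $\bar Z_d\to\End(Q_y)$. The identity of $Q$ gives a map $S_d\to Z_d$ of complexes of comodules, and the composite
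\[
x^*S_d\to x^*Z_d\to\bar Z_d\to\End(Q_y)
\]
sends $h$ to $h(y)\cdot\mathrm{id}$. As $E$ is finite and $y\neq0$, there is an invariant $h\in x^*S_d$ with $h(y)=1$, for some $d\ge d_0$. Thus the unit $K\to\End(Q_y)$ factors through $x^*Z_d$, equivariantly for $\gen g$. It follows that $Q_y$ is a retract of $x^*Z_d\otimes Q_y$. By Corollary~\ref{cor:line}, $Q_y$ is not $u$-acyclic. By Proposition~\ref{prop:known}(2), neither is $x^*Z_d$.

We have shown that $Y=\supp Z'\cup\bigcup_{d\ge d_0}\supp Z_d$. All these sets are constructible, and the constructible topology on $\Spec R$ is compact. So finitely many terms suffice, and their direct sum has support $Y$.
\end{proof}

\subsection{The classification}

\begin{prop}\label{prop:detect}
If $Z$ and $Z'$ are compact and $\supp Z'\subseteq\supp Z$, then $Z'\in\Thick(Z)$.
\end{prop}
\begin{proof}
Let $\varphi$ be the fiber map of $BP_*\to Z\otimes DZ$, so that $\varphi\otimes Z=0$. Let $E\subseteq G_x$ be elementary, and let $E'$ be a finite quotient through which $E$ acts on $x^*Z$ and $x^*Z'$. Every linear form on $M(E')$ extends to $M(E)$, and so comes from a point $(x,g)$ by Lemma~\ref{lem:oneparam}(2). Proposition~\ref{prop:known}(3) then gives $x^*Z'\in\Thick(x^*Z)$ over $E'$; in characteristic $0$ this is obvious.

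The objects that are killed by some tensor power of $\varphi$ form a thick subcategory. Hence $\varphi\otimes Z'$ is smash nilpotent on $E$. By Theorem~\ref{thm:nil}, $\varphi^{\otimes k}\otimes Z'^{\otimes k}=0$ for some $k$. So $Z'^{\otimes k}$ is a retract of $\operatorname{cofib}(\varphi^{\otimes k})\otimes Z'^{\otimes k}$, which lies in $\Thick(Z)$. Since compact objects are dualizable, $Z'\in\Thick(Z)$.
\end{proof}

\begin{thm}\label{thm:thick}
The map $\xi\mapsto\{Z:\xi\notin\supp Z\}$ is a homeomorphism $\fX\to\Spc(\Stable^\omega_{BP_*BP})$. The supports are exactly the invariant closed subsets of $\Spec R$ that can be cut out by finitely many equations. Taking supports is a bijection from thick subcategories to unions of such subsets.
\end{thm}
\begin{proof}
The description of the supports follows from Lemmas~\ref{lem:basic} and~\ref{lem:support} and Theorem~\ref{thm:realize}. By Lemma~\ref{lem:basic} again, the map is injective, and the closed subsets of $\fX$ are the intersections of supports. The closed subsets of the Balmer spectrum have the same description, so it remains to prove surjectivity.

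Let $\mathfrak p$ be a prime ideal. By Proposition~\ref{prop:detect}, the constructible set $\supp Z'\setminus\supp Z$ is nonempty whenever $Z'\notin\mathfrak p$ and $Z\in\mathfrak p$. These sets are closed under finite intersections, by taking tensor products of the $Z'$ and sums of the $Z$. By compactness they have a common point, and this point maps to $\mathfrak p$. The last claim is now Balmer's classification \cite[Thm.~4.10]{Bal}.
\end{proof}

\section{The individual heights}\label{sec:fibers}

We finish by making the finite height part of $\fX$ explicit. Let $\fX_n\subseteq\fX$ be the subspace of points of height $n$, and let $x_n\in\fX_n$ be the class with $g=1$.

\begin{prop}\label{prop:finite}
Let $n<\infty$. If $n$ is a positive multiple of $p-1$, then $\fX_n$ consists of $x_n$ and one further point $z_n$. Otherwise $\fX_n=\{x_n\}$. The specializations among the points of finite height are generated by
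\[
x_n\rightsquigarrow x_{n+1},\qquad z_n\rightsquigarrow x_n,\qquad z_n\rightsquigarrow z_{n+p-1}.
\]
\end{prop}
\begin{proof}
The case $n=0$ is clear. For $n>0$, every formal group law of height $n$ over $K$ is isomorphic to the Honda law. Its automorphism group is $\cO_D^\times$, where $D$ is the division algebra over $\mathbb Q_p$ of invariant $1/n$ \cite[App.~A2]{Rav86}. A nontrivial elementary subgroup of $D^\times$ has order $p$, and one exists if and only if $p-1$ divides $n$. By Lemma~\ref{lem:oneparam}(2), it carries a unique nontrivial one-parameter subgroup up to rescaling. Any two such subgroups are conjugate in $D^\times$ by the Skolem--Noether theorem. The group $D^\times$ is generated by $\cO_D^\times$ and the Frobenius endomorphism, and conjugation by the latter is induced by an automorphism of $K$. So there is a single class $z_n$.

The specialization $x_n\rightsquigarrow x_{n+1}$ is visible in $\Spec BP_*$, and $z_n\rightsquigarrow x_n$ comes from rescaling by $c\to0$. Let $n=k(p-1)$. By deformation theory \cite[Sec.~4]{Dri}, there is a formal $\Z_p[\zeta_p]$-module over $\overline{\F}_p[\![a]\!]$ whose height as a formal module is $k$ generically and $k+1$ on the special fiber. Choose a $p$-typical coordinate. The element $\sum_{i\ge1}z^{p^{-i}}$ is equal to its $p$th power, so it defines a one-parameter subgroup of the constant group generated by $\zeta_p$. The resulting map $\Spec\overline{\F}_p[\![a]\!]\to\Spec R$ gives $z_n\rightsquigarrow z_{n+p-1}$. There are no further specializations, because the conditions `height at least $n$' and `$g=1$' are closed.
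\end{proof}

\begin{cor}\label{cor:heights}
There are homeomorphisms
\[
\Spc(\Stable^\omega_{E(n)_*E(n)})\cong\bigcup_{k\le n}\fX_k,\qquad
\Spc(\Stable^\omega_{\Sigma(n)})\cong\fX_n,\qquad
\Spc(\Stable^\omega_{P_*})\cong\fX_\infty,
\]
where $0<n<\infty$.
\end{cor}
\begin{proof}
The category $\Stable_{E(n)_*E(n)}$ is the finite localization of $\Stable_{BP_*BP}$ away from $BP_*/I_{n+1}$ \cite[Sec.~6.1]{BH}. The support of this object consists of the points of height greater than $n$, since at those points its pullback has $K$ as a retract. This gives the first homeomorphism.

The other two categories are generated by the shifts of their units, see \cite[Sec.~4.1]{BH} for $\Sigma(n)$. We define supports in $\fX_n$ and $\fX_\infty$ as before, and they are closed as in Lemma~\ref{lem:support}. Pullback to the Honda law or the additive law is faithful, so Proposition~\ref{prop:unipotent} gives the nilpotence theorem in both categories. The proof of Proposition~\ref{prop:detect} then applies without change. By Theorem~\ref{thm:realize} and base change, the intersection of any basic set with $\fX_n$ or $\fX_\infty$ is a support. We conclude as in Theorem~\ref{thm:thick}.
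\end{proof}

Together with Proposition~\ref{prop:finite}, this proves the corollary stated in the introduction.

\begin{rem}
The space $\fX_\infty$ is given by explicit equations: it parametrizes the one-parameter subgroups of $1+K\{\!\{F\}\!\}F$, up to conjugation and the two scalings. We have not determined its irreducible components for odd $p$. Nor do we treat the exterior part of the odd primary Steenrod algebra, which does not occur in $BP_*BP$.
\end{rem}

\end{document}
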